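\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\up}{\uparrow}
\newcommand{\lr}{\leftrightarrow}

\begin{document}
\title{The half-integral unitary dual of $Sp(2n,\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, for every $n$, the irreducible unitary representations of $Sp(2n,\R)$ whose infinitesimal character has coordinates in $\frac12\Z$. Such a representation has an integral part and a strictly half-integral part. It is unitary exactly when the first part lies in an Arthur packet, an explicit transfer of the second part to an odd orthogonal group lies in an Arthur packet, and one reducibility condition coupling the two parts holds.
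\end{abstract}
\maketitle

\section{Introduction}
The unitary dual of a real reductive group is known only in special cases. Salamanca-Riba and Vogan \cite{SRV}, and later Vogan, conjectured bounds which confine the problem to small infinitesimal characters. Wong \cite{W} established both bounds for $U(p,q)$, and Davis and Mason-Brown \cite{DM} established Vogan's fundamental parallelepiped bound for all groups. The bounds leave open the question that motivated them: which of the remaining representations are unitary?

For one representation at a time, this is decided by the algorithm of \cite{ALTV} or the criterion of \cite{DV}. For $Sp(2n,\R)$ with $n$ arbitrary, lists are available under strong hypotheses, for instance in the spherical case \cite{B} and the strongly regular case \cite{SR}. Members of Arthur packets are known explicitly and are unitary \cite{BMSZ,MR20,AIMV}. For $p$-adic symplectic and split odd orthogonal groups, Atobe and M\'inguez \cite{AMi} proved that unitary representations of good parity lie in Arthur packets, and Lo \cite{Lo} classified those of purely bad parity.

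\smallskip
We answer the question for $Sp(2n,\R)$ at every half-integral infinitesimal character. Here both parities occur, and they interact. Let $\pi$ be irreducible with real infinitesimal character. The summands of its Langlands parameter with coordinates in $\Z$ define a representation $\pi_g$ of some $Sp(2n_g,\R)$. Those with coordinates in $\frac12+\Z$ define a representation $\pi_b$ of some $Sp(2n_b,\R)$. It is the Langlands quotient of $\sigma_1\times\dots\times\sigma_r\rtimes\one$, where the $\sigma_i$ are essentially square-integrable with decreasing exponents $\ge0$.

Let $a\ge0$ be the largest coordinate of the infinitesimal character of $\pi_b$, and take any odd $N\ge 2a+4$. Let $\one_N$ be the trivial representation of the compact group $SO(N)$, and define a representation of $SO(N+n_b,n_b)$ by
\[\pi_b^\natural=\text{the Langlands quotient of }\ \sigma_1\times\dots\times\sigma_r\rtimes\one_N .\]
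We write $\nu=|\det|$, and count the characters $1$ and $\sgn$ of $GL(k,\R)$ among the Speh representations.

\begin{theorem}\label{main}
Let $\pi$ be an irreducible representation of $Sp(2n,\R)$ with infinitesimal character in $(\frac12\Z)^n$. Then $\pi$ is unitary if and only if
\begin{itemize}
\item[(a)] $\pi_g$ belongs to an Arthur packet;
\item[(b)] $\pi_b^\natural$ belongs to an Arthur packet;
\item[(c)] there is no Speh representation $u$ for which $u\rtimes\pi$ and $u\nu^{1/2}\rtimes\pi$ are both reducible.
\end{itemize}
In (c) it suffices to test the finitely many $u$ whose infinitesimal character has all coordinates at most $a$.
\end{theorem}

We do not classify the unitary representations with other infinitesimal characters. For them we prove that (a) and (b) remain necessary (Corollary \ref{general}).

\begin{example}
Take $\pi_b=\chi\nu^{1/2}\rtimes\one$ with $\chi\in\{1,\sgn\}$. Condition (b) holds, and (c) asks that $\chi\rtimes\pi_g$ be irreducible. If $\pi_g=\one$, this selects $\chi=1$, as it should for $SL(2,\R)$. If $\pi_g$ is a discrete series of $SL(2,\R)$, it selects $\chi=\sgn$.
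\end{example}

The proof induces $\pi$ together with many Speh representations, until the constituents form a monomial basis. Unitarity can then be studied one Speh representation at a time, and a locality lemma glues the results. Multiplying by Speh representations and using unique factorization goes back to Tadi\'c's treatment of $GL(n)$ \cite{T}. The semisimplicity of $u\rtimes\pi$ is also the starting point of \cite{AMi,Lo}. Our use of poles of intertwining operators is modelled on \cite{KKKO}, and our monomial expansions resemble those of \cite{KP} for symmetric matrices.

\smallskip
Section \ref{prelim} collects the results we quote, and Section \ref{methods} develops the analytic tools. Section \ref{stable} constructs the monomial basis. Section \ref{fund} treats the fundamental case of a single Speh representation. Sections \ref{good} and \ref{bad} deal with the two parities separately, and Section \ref{final} proves Theorem \ref{main}.

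\section{Preliminaries}\label{prelim}
All representations have finite length and real infinitesimal character. The symbols $\times$ and $\rtimes$ denote normalized parabolic induction.

\subsection{Speh representations}
Let $\delta_m$ ($m\ge1$) be the discrete series of $GL(2,\R)$ with infinitesimal character $(\frac m2,-\frac m2)$. Form a graph of type $D_\infty$ with nodes $1,\sgn,\delta_1,\delta_2,\dots$ by joining $\delta_1$ to $1$ and $\sgn$, and $\delta_m$ to $\delta_{m+1}$. For a node $\rho$ and $k\ge1$, the {\bf Speh representation} $u=(\rho,k)$ is the Langlands quotient of $\rho\nu^{(k-1)/2}\times\dots\times\rho\nu^{(1-k)/2}$. Its {\bf height} $\hgt(u)$ is twice the largest coordinate of its infinitesimal character. With $(\rho,0)=1$, put
\[u^\up=(\rho,k+1)\times(\rho,k-1),\qquad u^\lr=\prod_{\rho'\sim\rho}(\rho',k).\]
Let $R$ be the sum of the Grothendieck groups of all $GL(k,\R)$. It is a polynomial ring in the $\rho\nu^x$.

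\begin{theorem}[\cite{V86,T,Sa,BR}]\label{gl}
\begin{itemize}
\item[(a)] A product of representations $u_i\nu^{x_i}$, with all $x_i$ in an open interval of length one, is irreducible. The representations $u$ and $u\nu^x\times u\nu^{-x}$, $0<x<\frac12$, are unitary.
\item[(b)] Each $u\nu^x$ is a prime element of $R$.
\item[(c)] In $R$ one has $u\nu^{1/2}\cdot u\nu^{-1/2}=u^\up+u^\lr$.
\end{itemize}
\end{theorem}

It follows that $u\nu^{1/2}\times u'\nu^{-1/2}$ is irreducible for $u\ne u'$. Otherwise, multiplying by $u'\nu^{1/2}$ and using (a) and (c), we would find that $u'\nu^{1/2}$ divides $u\nu^{1/2}\cdot u'^\up$.

\subsection{Parameters}
Write $\phi_\sigma$ for the Langlands parameter of $\sigma$. We compute in the ring of virtual representations of $W_\R$, with basis $\rho\nu^x$. Let $\langle Y\rangle$ be the multiplicity of the trivial representation in $Y$. The {\bf size} $\|Y\|$ is the linear function with $\|\rho\nu^x\|=x^2\dim\rho$. A self-dual $Y$ with exponents in $\frac12\Z$ is uniquely of the form
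\[Y=\sum_u Y(u)\,\phi_u,\qquad Y(u)=\langle(1-\nu)\phi_uY\rangle\in\Z .\]
Put $D=\nu^{1/2}+\nu^{-1/2}-\delta_1$, so that $\phi_{u^\up}-\phi_{u^\lr}=D\phi_u$.

Let $p(Y)$ be the order of the pole of $L(z,Y)/L(z+1,Y)$ at $z=0$. Inspecting the Gamma factors shows that the pole of $L(z,Y)$ has order $\langle Y\sum_{j\ge0}\nu^{j/2}\mathrm{Sym}^j\delta_1\rangle$. The series is the inverse of $\nu^{1/2}D$. Hence
\begin{equation}\label{pole}
p(\nu^{1/2}DY)=\langle(1-\nu)Y\rangle .
\end{equation}

\subsection{Langlands classification}
The group $G$ runs over one of two families: all $Sp(2n,\R)$, or all $SO(p,q)$ with $p+q$ odd. An irreducible $\pi$ is given by a parameter $\phi_\pi$ and a character $\eta_\pi$ of its component group. Every such $\pi$ is Hermitian.

A {\bf class} is a coset of $\Z$ in $\R$, up to sign. The {\bf good} class is $\Z$ for $Sp$ and $\frac12+\Z$ for $SO$. The other class in $\frac12\Z$ is {\bf bad}. Parameters decompose by the classes of their coordinates. The geometric parameter space of \cite{ABV} decomposes accordingly, and \cite[Theorem 1.24]{ABV} gives the following.

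\begin{itemize}
\item[(L1)] An irreducible $\pi$ amounts to one irreducible {\bf factor} for each class, and multiplicities in standard modules are products over the classes. If $\sigma$ lies in one class, then $\sigma\rtimes$ changes only that factor. For a class outside $\frac12\Z$, the factor is a representation of a general linear group, and $\sigma\rtimes$ acts on it by the product in $R$.
\item[(L2)] In the Grothendieck group, $\sigma\rtimes\pi=\sigma^\vee\rtimes\pi$. For irreducible $\sigma$ and $\pi$, its {\bf Langlands constituents} have parameter $\phi=\phi_\sigma+\phi_\sigma^\vee+\phi_\pi$. There is one for each extension of $\eta_\pi$, and it has multiplicity one. Any other constituent has a parameter $\phi'$ of smaller size, and in the half-integral case $D$ divides $\phi-\phi'$.
\end{itemize}
The last assertion says that $\phi$ and $\phi'$ have the same infinitesimal character and conjugate elements $y$, in the notation of \cite{ABV}. It holds for self-dual parameters of general linear groups too. In the half-integral case we write $\pi=\pi_g\times\pi_b$ for the two factors. Factors in other classes are suppressed when they play no role.

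\subsection{Arthur packets}
An Arthur parameter of good parity is a parameter $\psi$ in the good class with all $\psi(u)\ge0$. Put $\pi_\psi=\prod u^{\psi(u)}\in R$. Define a linear map $T$ from $R$ to the Grothendieck group of our family modulo $2$ as follows. If $\phi$ is a parameter of the family in the good class, the standard module $I_\phi$ goes to the sum of all standard modules of the family with parameter $\phi$. All other $I_\phi$ go to zero. We use three results.

\begin{itemize}
\item[(A1)] The element $\Theta_\psi=T(\pi_\psi)$ is a sum of members of the Arthur packet of $\psi$, and these are unitary \cite{A13,MR20,AAM,AMe,AIMV}. Indeed, $\Theta_\psi$ is the stable character of the packet modulo $2$, because twisted and ordinary multiplicities of self-dual representations agree modulo $2$.
\item[(A2)] If $V$ is a product of Speh representations in the bad class, then $V\rtimes\one$ is irreducible \cite{MR19,MR20}.
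\item[(A3)] Let $\tau$ be tempered, and let $\rho$ be a summand of $\phi_\tau$ in the good class. The self-intertwining operator of $\rho\rtimes\tau$ is a scalar, which depends on $\eta_\tau$ exactly through the factor $\eta_\tau(\rho)$. This is the tempered local intertwining relation \cite[\S2.4]{A13}, \cite{I}.
\end{itemize}

For $X,C,\sigma\in R$ with $X=X^\vee$, we have
\begin{equation}\label{Tmap}
T(C+C^\vee)=0,\qquad T(\sigma\sigma^\vee X)=\sigma\cdot T(X).
\end{equation}
The first identity is clear. The second is clear for standard $\sigma$, and in general the cross terms have the form $C+C^\vee$.

\section{Methods for testing unitarity}\label{methods}
\subsection{Jantzen filtration}
Consider the standard intertwining operators
\[J(\sigma,X):\sigma\nu^z\rtimes X\to\sigma^\vee\nu^{-z}\rtimes X,\qquad j(\sigma,\sigma'):\sigma\nu^z\times\sigma'\to\sigma'\times\sigma\nu^z ,\]
where $\sigma^\vee$ is $\sigma$ composed with the inverse transpose. Each defines a Jantzen filtration at $z=0$. We index a layer by the order of the pole of the operator on it. The indices of the nonzero layers are the {\bf levels}; an irreducible module has only one. With $r=\Lambda^2$ for $Sp$ and $r=\mathrm{Sym}^2$ for $SO$, put
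\[\ell(\sigma,\phi)=p(\phi_\sigma\phi)+p(r\,\phi_\sigma).\]

\begin{lemma}\label{levels}
Let $\sigma,\sigma',\pi$ be irreducible.
\begin{itemize}
\item[(a)] The Langlands constituents of $\sigma\rtimes\pi$ have level $\ell(\sigma,\phi_\pi)$. That of $\sigma\times\sigma'$ has level $p(\phi_\sigma\phi_{\sigma'}^\vee)$.
\item[(b)] If $Y$ is a subquotient of $X$, the levels of $\sigma\rtimes Y$ lie between the extreme levels of $\sigma\rtimes X$.
\item[(c)] Suppose $\sigma\times\sigma'$ and $\sigma^\vee\times\sigma'$ are irreducible. Then $J(\sigma,\sigma'\rtimes X)$ is $\sigma'\rtimes J(\sigma,X)$, up to invertible operators and a scalar independent of $X$. Layers correspond, and levels shift by $p(\phi_\sigma(\phi_{\sigma'}+\phi_{\sigma'}^\vee))$. If $\sigma=\sigma^\vee$, the leading coefficients are conjugate up to a constant.
\item[(d)] For any of these operators, the sum of the $K$-characters of the layers, weighted by their levels, is additive under composition and under filtrations of either argument.
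\item[(e)] In $u\nu^{1/2}\times u\nu^{-1/2}$, the level of $u^\lr$ is one less than that of $u^\up$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The stated level is the order of the pole of Langlands' normalizing factor \cite{A89}. Factor the normalized operator into corank one operators for essentially tempered data. Each factor is unitary, or is a Langlands operator, or is the inverse of one. So it is regular and nonzero on the lowest $K$-types, which have multiplicity one.

(b) Both $J$ and $J^{-1}$ are natural in $X$.

(c) The operator is the composite of $j(\sigma,\sigma')$, $J(\sigma,X)$ and $j(\sigma',\sigma^\vee)$. The outer two are invertible at $z=0$ after normalization.

(d) On each $K$-type the sum is the order of the pole of the determinant.

(e) Put $s=u\nu^{1/2}$ and apply (d) to $j(s,s\times s^\vee)=j(s,s^\vee)\,j(s,s)$. The modules $s\times s$, $s\times u^\up$ and $s\times u^\lr$ are irreducible. The levels of the last two differ by $p(\phi_sD\phi_u)$, which is $1$ by \eqref{pole}.
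\end{proof}

\subsection{Complementary series}
For a Speh representation $u$, let $\mathcal R(u,X)$ be the leading coefficient of $J(u,X)$. If $X$ is irreducible and unitary, it is a multiple of a unitary involution of $u\rtimes X$.

\begin{lemma}\label{comp}
Let $X$ be irreducible and unitary. Assume that its factors in classes outside $\frac12\Z$ are products of representations $u'\nu^x$ with $|x|<\frac12$. For $0<y<\frac12$, the module $u\nu^y\rtimes X$ is irreducible, and it is unitary if and only if $\mathcal R(u,X)$ is scalar. In that case the constituents of $u\nu^{1/2}\rtimes X$ are unitary. If moreover $X$ is half-integral and $u\nu^{1/2}\rtimes X$ is irreducible, the constituents of $u\nu\rtimes X$ are unitary.
\end{lemma}
\begin{proof}
Irreducibility follows from (L1) and Theorem \ref{gl}(a); for half-integral $X$ it holds whenever $2y\notin\Z$. As $y\to0$, the invariant form tends to $\langle\mathcal R(u,X)\,\cdot,\cdot\rangle$. Signatures are constant in irreducible families, and constituents of limits of unitary modules are unitary.
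\end{proof}

\begin{definition}
An irreducible $\pi$ in the good or the bad class is {\bf tame} if it is a factor of some irreducible unitary representation.
\end{definition}

When we apply operators to a tame $\pi$, we mean this unitary representation. In particular $V\rtimes\pi$ is semisimple for every product $V$ of Speh representations.

\begin{lemma}\label{tame}
Let $\pi$ be tame, and let $\sigma$ be $u$ or $u\nu^{1/2}$, whichever lies in the class of $\pi$. Then the constituents of $\sigma\rtimes\pi$ are tame.
\end{lemma}
\begin{proof}
This is clear for $\sigma=u$. Let $\sigma=u\nu^{1/2}$, and let $X$ be unitary with factor $\pi$. A parameter in a class outside $\frac12\Z$ is an integral combination of parameters of representations $u'\nu^x$ with $|x|<\frac12$. After inducing with enough $u'\nu^x\times u'\nu^{-x}$ and taking the Langlands constituent, $X$ satisfies the assumption of Lemma \ref{comp}. Now replace $X$ by an irreducible summand of an eigenspace of $\mathcal R(u,X)$. This keeps the factor $\pi$, and makes $\mathcal R(u,X)$ scalar by Lemma \ref{levels}(c). Apply Lemma \ref{comp}.
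\end{proof}

\subsection{A locality lemma}
\begin{lemma}\label{local}
Let $w_1,\dots,w_m$ be distinct Speh representations, $U=w_1^\mu\times\dots\times w_m^\mu$, and $X$ irreducible. For each $i$ write $U\cong w_i^\mu\times U_i$. Suppose that $e\in\mathrm{End}(U\rtimes X)$ is, for every $i$, induced from an endomorphism of $U_i\rtimes X$. Then $e$ is scalar.
\end{lemma}
\begin{proof}
We use smooth vectors. Let $U$ and $w_i^\mu$ be representations of $GL(d)$ and $GL(d_i)$. Let $\cY$ and $\cY_i$ be the Grassmannians of isotropic subspaces of these dimensions. Realize $U\rtimes X$ as sections of a bundle on $\cY$. For each $i$, the fibre at $x$ is a space of sections over $Gr(d_i,x)\subset\cY_i$. So $C^\infty(\cY_i)$ acts fibrewise, and $e$ commutes with this action.

The kernel of $e$ is an invariant distribution on $\cY\times\cY$. Take an orbit open in its support, a point $(x,x')$ of this orbit, and its stabilizer $Q$. By Bruhat's theory \cite{KV}, the transverse symbol of the kernel is a nonzero continuous form $\beta(v,v',\xi)$, invariant under $Q$ up to a character. Here $v$ is in the fibre at $x$, $v'$ is in the fibre of the contragredient at $x'$, and $\xi$ is in a symmetric power of the conormal space. If the support is the diagonal, the centre of $GL(d)$ forces the transverse order to be zero, and $e$ is scalar by Schur's lemma. So assume that $H=x\cap x'$ has dimension less than $d$.

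Restrict $\xi$ to a minimal $Q$-submodule on which $\beta\ne0$. Then $\beta$ factors through an irreducible quotient of it. Let $E\neq0$ be the quotient of the fibre at $x'$ by the kernel of $\beta$. The intersection of $Q$ with the unipotent radical of the stabilizer of $x$ acts trivially on $v$ and $\xi$, hence on $E$. Therefore $E$ is a Hausdorff quotient of a Jacquet module of the fibre. In particular it has finite length as a representation of a Levi subgroup $GL(H)\times L'$ of $Q$.

For $f\in C^\infty(\cY_i)$ we have $\beta(fv,v',\xi)=\beta(v,fv',\xi)$. So $C^\infty(\cY_i)$ acts on $E$, and a function vanishing on $Gr(d_i,x)$ or on $Gr(d_i,x')$ acts by zero. These two submanifolds meet cleanly in $Gr(d_i,H)$. Thus $E$ is the quotient of a space of sections over $Gr(d_i,H)$ by a closed subspace, stable under $GL(H)$ and under multiplication by functions. Such a subspace consists of all sections with values in a closed subbundle. Hence $E$ is parabolically induced to $GL(H)$ from a representation on which $GL(d_i)$ acts through copies of $w_i^\mu$, twisted by a real power of $\nu$.

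So the nonzero class of $E$ in $R\otimes K(L')$ is divisible by the $\mu$-th power of a twist of $w_i$, for every $i$. These twists are distinct primes. Therefore $\dim H\ge\sum d_i=d$, a contradiction.
\end{proof}

\section{Stable representations}\label{stable}
\subsection{Vertices and squares}
Fix the good class of either family, or the bad class of $Sp$. Fix an integer $h\ge2$ with $h/2$ in this class. Let $M_h$ be the span of the irreducible representations in the class whose coordinates have absolute value at most $h/2$.

A {\bf vertex} is a Speh representation $v$ with $\hgt(v)\le h$ and $\hgt(v)\equiv h \pmod 2$. A {\bf square} is $s=u\nu^{1/2}$ with $\hgt(u)\le h-1$ and $\hgt(u)\equiv h-1 \pmod 2$; we label it by $u=(\rho,k)$. Those of height at most $h-2$ are {\bf inner}. The letter $V$ denotes a monomial in vertices. The products $s^\up=u^\up$ and $s^\lr=u^\lr$ are such monomials, and on $M_h$
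\[s^2=s^\up+s^\lr .\]
Put $\partial s=D\phi_u$, which has size $\frac12\dim\phi_u$, and put $H_s(\phi)=p(\phi_s\phi)$. By \eqref{pole},
\begin{equation}\label{dual}
H_s(\partial s')=\delta_{s,s'} .
\end{equation}
Thus a difference of parameters in $M_h$ that is divisible by $D$ equals $\partial H=\sum H_s\,\partial s$, and it is determined by the integers $H_s$.

Call $\pi$ {\bf deep} if $\phi_\pi(v)\ge2$ for all vertices. Then $\sigma\rtimes\pi$ has a unique Langlands constituent $\pi[\sigma]$ for every irreducible $\sigma$ in the range. Deep representations are tame. Indeed, working down from the largest $k$, we can write
\[\phi_\pi=\phi_\tau+\sum_{s\in Y}\phi_{s^\up}+2\phi_V\]
with $\tau$ tempered and $Y$ a set of squares, and Lemma \ref{tame} applies.

\subsection{The monomial basis}
\begin{proposition}\label{bounded}
For every irreducible $\pi\in M_h$, the length of $V\rtimes\pi$ is bounded independently of $V$.
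\end{proposition}
\begin{proof}
Call $\pi$ bounded if this holds, and let $\lambda(X)$ count the unbounded constituents of $X$. Induction never kills a nonzero module, and $s^2=s^\up+s^\lr$. So $s\rtimes\pi$ has an unbounded constituent if and only if $\pi$ is unbounded.

Let $\pi'$ be a constituent of $V\rtimes\pi$. By Lemma \ref{levels}(a)--(c), the integers $H_s(\phi_{\pi'}-\phi_\pi-2\phi_V)$ are bounded independently of $V$. So these differences lie in a finite set. Suppose $\pi$ is unbounded. Among the unbounded $\pi'$, with $V$ divisible by a large fixed monomial, choose one with $\|\phi_{\pi'}-2\phi_V\|$ minimal, and rename it $\pi$. It is {\it extremal}: it is deep, and for every $V$ the only unbounded constituent of $V\rtimes\pi$ is $\pi[V]$.

For extremal $\pi$ we have $\lambda(Vs^2\pi)=2$. So $\lambda(Vs\pi)$ is $1$ or $2$, and it increases with $V$. The constituent $\pi[Vs]$ is unbounded, since $\pi[Vs^\up]$ occurs in $s\rtimes\pi[Vs]$. Say that $s$ is {\it settled} if $\lambda(Vs\pi)=1$ for all $V$.

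If $s$ is not settled, replace $\pi$ by some $\pi[V]$, so that $\lambda(Vs\pi)=2$ for all $V$. Both unbounded constituents of $s\rtimes\pi$ contribute to any further induction. Hence $\pi[s]$ is extremal, and $s$ is settled for it. A square $s'$ settled for $\pi$ stays settled for $\pi[s]$, because $\pi[s']$ is extremal and so $\lambda(Vss'\pi)\le2$. We may therefore assume that every square is settled.

Now all layers of $s\rtimes\pi$, except the one containing $\pi[s]$, have only bounded constituents. By Lemma \ref{levels}(c), the layers of $s\rtimes(V\rtimes\pi)$ of level other than $\ell(s,\phi_{\pi[V]})$ have bounded total length. The module $V\rtimes\pi$ is semisimple, since $\pi$ is tame. Each summand $\pi'\ne\pi[V]$ has $H_s(\phi_{\pi'})\ne H_s(\phi_{\pi[V]})$ for some $s$, and so contributes to one of these layers. The number of summands is therefore bounded, a contradiction.
\end{proof}

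Call a deep $X$ {\bf stable} if $V\rtimes X$ is irreducible for all $V$. Let $M_h'$ be obtained from $M_h$ by inverting the vertices; by (L2) it contains $M_h$. By the proposition, the elements $X/V$ with $X$ stable form a basis $\cB_h$ of $M_h'$. Each $b\in\cB_h$ has a virtual parameter $\phi_b$ and a character $\eta_b$, which determine it.

An irreducible $\pi$ is a finite sum of elements of $\cB_h$, its {\bf terms}. They are the constituents of $V\rtimes\pi$ for large $V$, divided by $V$. Let $S(\pi)$ be the set of terms. Those of maximal size are the {\bf leading terms}. They have parameter $\phi_\pi$ and coefficient one, and each of them determines $\pi$.

\subsection{Action of the squares}
Since $s^2b$ has two terms, $sb$ has one or two. In the second case we say that $b$ {\bf splits} at $s$.

\begin{lemma}\label{squares}
\begin{itemize}
\item[(a)] If $b$ does not split at $s$, then $sb$ splits at $s$ and has parameter $\phi_b+\phi_{s^\up}$. Every element which splits at $s$ arises in this way.
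\item[(b)] Let $X$ be stable. Then $s\rtimes X$ has the single level $\ell=\ell(s,\phi_X)$ if $X$ does not split at $s$, and the two levels $\ell,\ell-1$ if it does.
\item[(c)] Multiplication by vertices or by other squares does not affect splitting at $s$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The first claim is clear. If $sb=b_1+b_2$, then each $sb_i$ is a single term, say $sb_1=s^\up b$. So $b=s\cdot(b_1/s^\up)$.

(b) The first case is Lemma \ref{levels}(a). In the second we may take $X=s\rtimes X'$, with $X'$ not split at $s$. Then $J(s,X)$ is the composite of $j(s,s)$, $J(s,X')$ and $j(s,s^\vee)$. The first two have one level, and Lemma \ref{levels}(e) applies to the third.

(c) Lemma \ref{levels}(b),(c) applies to another square, by the remark after Theorem \ref{gl}. So by (b), non-splitting is preserved. By (a), so is splitting.
\end{proof}

A {\bf base point} is an element of $\cB_h$ which splits nowhere. Every $b\in\cB_h$ is uniquely a base point times a product of distinct squares.

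\section{The fundamental case}\label{fund}
\subsection{One vertex}
Fix an inner vertex $w=(\rho,k)$, and put $w^*=w\nu$. The {\bf vertical} squares at $w$ are the top square $t=(\rho,k+1)$ and the bottom square $t'=(\rho,k-1)$. The {\bf horizontal} squares are $s_i=(\rho_i,k)$ for $\rho_i\sim\rho$. Put $A=tt'$ and $B=\prod s_i$. Then
\begin{equation}\label{exch}
ww^*=A+B,\qquad t^2=Ow+Z_+,\qquad t'^2=wI+Z_-,\qquad s_i^2=P_i+wW_i .
\end{equation}
The capital letters in the last three relations are monomials in the other vertices, and $Z:=Z_+Z_-=\prod P_i$. For $k=1$ there is no bottom square, and we set $t'=Z_-=1$ and $I=0$.

Let $\kappa=0$ if $k=1$ and the class is good, and $\kappa=1$ otherwise. Define
\[n_w(b)=\phi_b(w)+\kappa+1-\#\{\text{vertical squares at $w$ at which $b$ splits}\}.\]
Multiplication by $w$ raises $n_w$ by $2$. The other vertices, and the squares not at $w$, preserve it. If $s$ is a square at $w$, then exactly one term of $sb$ has the same $n_w$ as $b$, and a second term has $n_w(b)+2$.

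Call $b$ {\bf tight} at $w$ if $n_w(b)=0$. Its {\bf flip} $b^w$ is then the unique tight term of $ABb/Z$. Since $A^2\equiv B^2\equiv Z$ modulo $w$, the flip is an involution. Modulo terms with $n_w>0$, it commutes with the squares and the other vertices. It reverses splitting exactly at the squares at $w$, and \eqref{exch} gives
\begin{equation}\label{flip}
\phi_{b^w}=\phi_b+\sum_{s\text{ vertical}}\pm\,\partial s,
\end{equation}
with the sign $+$ when $b$ does not split at $s$. Of $b$ and $b^w$, the one that splits at $t$ has the larger size.

Let $M^w$ be obtained from $M_h$ by inverting the vertices other than $w$. It has a basis of elements $X/V$, where $X$ is irreducible, $V$ is prime to $w$, and $X$ stays irreducible under induction with all other vertices. We call these elements {\bf $w$-irreducible}, and tame if $X$ can be chosen tame. Each $b\in\cB_h$ is the leading term of exactly one of them, because $\phi_b$ becomes a genuine parameter after adding other vertices (here $O$ is a vertex, as $w$ is inner). Sums of $w$-irreducible elements are called {\bf effective}. Vertices, squares and $w^*$ preserve effectivity.

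\begin{theorem}\label{one}
\begin{itemize}
\item[(a)] The number $n_w(b)$ is always even, and $b$ is $w$-irreducible if and only if $n_w(b)\ge2$.
\item[(b)] If $b$ is tight, then $b+b^w$ is $w$-irreducible, and $\mathcal R(w,b+b^w)$ is not scalar.
\item[(c)] Every tame $w$-irreducible element is one of those in (a) and (b).
\end{itemize}
\end{theorem}

\begin{proof}[Proof of (a)]
If a single term $b$ is effective, so is each term of $sb$, because two such terms lie in different layers by Lemma \ref{squares}(b). Hence $b$ is effective if and only if its base point is.

Let $b_0$ be a base point. We claim that $w^{-j}b_0\notin M^w$ for large $j$. Theorem \ref{gl}(c) is the $T$-system of type $D$, so its relations are exchange relations of a cluster algebra \cite{HL}. By the Laurent phenomenon \cite{FZ}, each $\rho'\nu^x$ with coordinates in our range is a Laurent polynomial in $w^*$, the squares, and the vertices other than $w$.

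Specialize these vertices to generic complex numbers. Specialize the squares to power series in $w$ satisfying $s^2=s^\up+s^\lr$, with signs chosen so that $A+B\equiv0$ modulo $w$. Since $A^2-B^2$ vanishes to exactly first order, $w^*$ and the squares become units of $\C[[w]]$. So $R$ acts through $\C[[w]]$ on the $\C((w))$-vector space obtained from $M_h'$. Now $M_h$ is generated over $R$ by finitely many tempered representations. The image of $M^w$ is therefore contained in a lattice, while the image of $b_0$ is nonzero. This proves the claim.

Let $X=w^jb_0$ be effective with $j$ minimal. It remains to show that $n_w(X)=2$. The element $w^*X=AX/w+BX/w$ is effective, and its two terms are not, so it is $w$-irreducible. Represent $X$ by a module for which $\sigma\rtimes X$ is irreducible for $\sigma=w,w^*,A,B$.

Apply Lemma \ref{levels}(d) to $J(w\times w^*,X)$ in two ways. The constituents $A\rtimes X$ and $B\rtimes X$ have levels $\ell(A,\phi_X)$ and $\ell(B,\phi_X)$. On the other hand, the operator is the composite of $J(w^*,X)$, $j(w,w^{*\vee})$ and $J(w,X)$. Only the middle one has two levels, and they differ by one. Hence
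\[\ell(A,\phi_X)-\ell(B,\phi_X)=1 .\]
We have $\phi_A-\phi_B=\nu^{1/2}D\phi_w$. With $S=\nu^{1/2}+\nu^{-1/2}$ we also have $r\phi_A-r\phi_B=\nu(S^2-\delta_1^2)\,r\phi_w$. By \eqref{pole},
\[\ell(A,\phi_X)-\ell(B,\phi_X)=\phi_X(w)+\langle(1-\nu^2)\,r\phi_w\rangle .\]
The last term is the total multiplicity of $(1,1)$ and $(1,3)$ in $r\phi_w$. For $k\ge2$, one of these two lies in $\Lambda^2\phi_w$ and the other in $\mathrm{Sym}^2\phi_w$. For $k=1$ only $(1,1)$ occurs, and it lies in $r\phi_w$ exactly when the class is bad. So the last term is $\kappa$, and $n_w(X)=\phi_X(w)+\kappa+1=2$.
\end{proof}

\begin{proof}[Proof of (b)]
Up to other vertices, each pair $b+b^w$ is the tight part of $Yw^*X$, with $X$ as above and $Y$ a product of distinct squares. We use induction on $Y$; the case $Y=1$ was just treated. A square not at $w$ takes a pair that does not split there to a pair, and this is $w$-irreducible by (a). If $s$ is a square at $w$, then $s(b+b^w)$ is a pair plus one term with $n_w=2$. The corresponding module is reducible, because one of $b,b^w$ splits at $s$ and so there are two levels. A single tight term is not effective. Hence the pair is $w$-irreducible.

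Put $j(z)=j(w,w^*)$. Up to a scalar, $J(w,w^*\rtimes X)$ is $j(-z)^{-1}J(w,X)\,j(z)$, and the middle factor is a scalar times $1+O(z)$. By Lemma \ref{levels}(e), $j(z)$ is a scalar times $\mathrm{diag}(1,z)$ in suitable holomorphic bases. So the leading coefficient of the composite is triangular, and acts by opposite scalars on the constituents $AX$ and $BX$. By Lemma \ref{levels}(c), the same holds for $YAX$ and $YBX$. One of these contains $wb$ and the other contains $wb^w$.
\end{proof}

\begin{proof}[Proof of (c)]
Suppose a tame $w$-irreducible element is not of the stated form. Its leading term $b$ then has $n_w(b)<0$, or is tight and does not split at $t$. We may multiply by $w$ or by a square and pass to the Langlands constituent, by Lemma \ref{tame}. Use these operations to make $b$ split at $t'$ (if $k\ge2$) and nowhere else, and then to make it tight. The only multiplication by a square which raises $n_w$ is the one that removes splitting at $t$, and it is needed only when $n_w(b)\le-2$. We obtain a tame element $Y_0$ with leading term $t'X/w$, where $X$ is a base point with $n_w(X)=2$.

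Consider the effective element $(w^*)^2X=(A+B)^2X/w^2$. Relative to $ZX/w^2$, its terms have the following parameters:
\[\begin{array}{c|c|c|c|c}
OI\,X & OZ_-X/w & IZ_+X/w & ABX/w^2 & \text{terms of }B^2X/w^2\\ \hline
2\partial t+2\partial t' & 2\partial t & 2\partial t' & \partial t+\partial t' & -2\sum_{\text{some }i}\partial s_i
\end{array}\]
For $k=1$ the first and third are absent, and $\partial t'=0$. The term $OIX$ has the largest size and is $w$-irreducible, so we may remove it. In the effective remainder $F$, the term $OZ_-X/w$ has the largest size. Hence the terms of $Y_0$ are among those of $t'F/(OZ_-)$. By the table, the leading term of $Y_0$ has strictly larger $H_t$ than all its other terms.

Since $V\rtimes Y_0$ is semisimple, Lemmas \ref{levels}(c) and \ref{squares}(b) show that the top layer of $t\rtimes Y_0$ has the single term $tt'X/w$. This term is tight and effective, contrary to (a).
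\end{proof}

\subsection{All vertices together}
\begin{definition}
An element of $M_h'$, or of $M_h'/2$, is {\bf balanced} at $w$ if all its terms have $n_w\ge0$, and $b$ and $b^w$ have equal coefficients for all tight $b$. It is balanced if this holds at every inner vertex.

{\bf Linkage} is the equivalence relation on $\cB_h$ generated by flips and by being terms of the same element of $\cB_{h-2}$.
\end{definition}

Squares and the other vertices preserve being balanced at $w$. By Theorem \ref{one}, tame representations are balanced.

\begin{proposition}\label{linked}
Let $\pi\in M_{h-2}$ be irreducible. If $\pi$ is balanced, then $S(\pi)\subset\cB_h$ is a union of linkage classes. If $\pi$ is tame, it is a single class.
\end{proposition}
\begin{proof}
For the first claim it suffices to show that $b,\tilde b\in\cB_{h-2}$ are equal if they have a common term $b^+$. Let $s$ be an inner square. If $b$ does not split at $s$, there is a single level. By Lemmas \ref{levels} and \ref{squares}, $b^+$ does not split at $s$ and $H_s(\phi_{b^+})=H_s(\phi_b)$. The same equality follows when $b$ splits, by writing $b=sb'$. Hence $\phi_b=\phi_{\tilde b}$.

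Now let $\rho$ be an inner vertex with $k=1$. The operator $\mathcal R(\rho,b)$ is a scalar. By Lemma \ref{levels}(c), it determines and is determined by $\mathcal R(\rho,b^+)$. Computing it on lowest $K$-types and using (A3) gives $\eta_b(\rho)=\eta_{\tilde b}(\rho)$ in the good class. In the bad class there is no $\eta$. So $b=\tilde b$.

Let $\pi$ be tame, and let $U$ be the product of the $\mu$-th powers of all vertices, with $\mu$ large. Let $e$ be the projection of the semisimple module $U\rtimes\pi$ onto the constituents in one linkage class. Write $U=w^\mu\times U_w$, and let $Y$ be a summand of $U_w\rtimes\pi$. All constituents of $w^\mu\rtimes Y$ are linked. For inner $w$ this is Theorem \ref{one}(c). For the other $w$, they are terms of one element of $\cB_{h-2}$. So $e$ satisfies the hypothesis of Lemma \ref{local}, and it is $0$ or $1$.
\end{proof}

\begin{corollary}\label{red}
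Let $\pi\in M_{h-2}$ be irreducible and balanced, and let $w$ and $s$ be inner. If some term is tight at $w$, then $w\rtimes\pi$ is reducible. If some term splits at $s$, then $s\rtimes\pi$ is reducible. For tame $\pi$ both converses hold.
\end{corollary}
\begin{proof}
The first two claims follow from Theorem \ref{one}(b) and Lemma \ref{squares}(b), together with Lemma \ref{levels}. Suppose $\pi$ is tame and no term is tight at $w$. Multiplication by $w$ preserves the relations generating linkage on $S(\pi)$, so all terms of $w\rtimes\pi$ are linked. Each constituent is tame, and therefore contains all these terms. A leading term has coefficient one, so there is only one constituent. The same argument works for $s$ if no term splits at $s$; in that case no flip in $S(\pi)$ involves $s$.
\end{proof}

\section{Good parity}\label{good}
In this section the class is good, for either family. Then
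\begin{equation}\label{ngood}
n_w(b)=\phi_b(w)+\#\{\text{vertical squares at $w$ at which $b$ does not split}\}.
\end{equation}

\begin{theorem}\label{arthur}
For irreducible $\pi\in M_{h-2}$, the following are equivalent: $\pi$ is unitary; $\pi$ is tame; $\pi$ is balanced; $\pi$ belongs to an Arthur packet.
\end{theorem}

Only the implication from the third condition to the fourth remains to be proved. We first find the Arthur parameter, and then locate $\pi$ in its packet.

\subsection{The Arthur parameter}
\begin{lemma}\label{sweep}
Let $\pi\in M_{h-2}$ be balanced, with a leading term $b$. There is a set $Y$ of inner squares, at none of which $b$ splits, such that $\psi=\phi_\pi+\sum_{s\in Y}\partial s$ has all $\psi(v)\ge0$.
\end{lemma}
\begin{proof}
Two inner vertices $v=(\rho,k)$ and $w=(\rho',k+1)$ with $\rho\sim\rho'$ share two squares, namely the top square of $v$ and the bottom square of $w$. We claim that a term which is tight at both $v$ and $w$ splits at both squares.

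By \eqref{flip} and \eqref{ngood}, the flip at one vertex changes $n$ at the other by $+1$ for each shared square where the term splits, and by $-1$ for each where it does not. If it splits at neither, we get a term with $n=-2$. If it splits at exactly one, we can flip at $v$ and $w$ alternately forever, and $H_s$ is unbounded for a shared square $s$. Both are impossible in the finite balanced set $S(\pi)$. This proves the claim.

Start from $b$ and run through $k$ in decreasing order. At stage $k$, flip every inner vertex $v=(\rho,k)$ at which the current term is tight and does not split at the bottom square, and put that square in $Y$. Flips at one stage do not interfere with each other. The bottom square of $v$ is untouched before stage $k$, so $b$ does not split on $Y$.

Suppose the current term is tight at $v$ at the start of stage $k$. We show that it splits at the top square of $v$. If some $(\rho',k+1)$ with $\rho'\sim\rho$ was flipped, that vertex is still tight, and the claim applies. If none was, but $(\rho,k+2)$ was flipped, then that flip made the term split there. Otherwise the squares at $v$ are untouched, and $b$ itself is tight at $v$. Since $b$ has maximal size, it splits at the top square.

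By \eqref{flip}, $\psi(v)$ is the multiplicity of $v$ in the parameter at the start of stage $k$, plus one if the bottom square is put in $Y$. By \eqref{ngood}, this is $\ge0$ if $n_v\ge2$, and it is $0$ if $n_v=0$. Vertices which are not inner have $\psi(v)=0$.
\end{proof}

\subsection{Terms of Arthur packets}
By \eqref{Tmap} and Theorem \ref{gl},
\begin{equation}\label{theta}
v\,\Theta_\psi=\Theta_{\psi+2\phi_v},\qquad s\,\Theta_\psi=\Theta_{\psi+\phi_{s^\up}}+\Theta_{\psi+\phi_{s^\lr}} .
\end{equation}
The first identity defines $\Theta_\psi\in M_h'/2$ for virtual $\psi$. Let $c(\psi,b)\in\Z/2$ be the coefficient of $b$ in $\Theta_\psi$. By (L2), $c(\phi_b,b)=1$.

\begin{lemma}\label{support}
If $c(\psi,b)\ne0$, then $\psi=\phi_b+\partial H$, where
\begin{itemize}
\item[(a)] $H_s\ge0$ for every square $s$ which is not inner;
\item[(b)] $\psi(w)\le n_w(b)$ for every inner vertex $w$.
\end{itemize}
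\end{lemma}
\begin{proof}
(a) Let $s=(\rho,k)$ and $\sigma=\rho\nu^{k/2}$. By \eqref{pole}, $p(\phi_\sigma\,\partial s')=\delta_{s,s'}$. The largest coordinate of $\sigma$ is $h/2$. So for any $\sigma'=\rho'\nu^x$ in our range with $x>k/2$, the value $L(1,\phi_\sigma\phi_{\sigma'}^\vee)$ is finite, and $\sigma\times\sigma'$ is irreducible \cite[I.6.3]{MW}. Hence, for a standard module $X$ in $M_h$, all normalized corank one factors of $J(\sigma,X)$ are regular at $z=0$.

By Lemma \ref{levels}(a),(b), the function $p(\phi_\sigma\phi^\vee)$ does not increase when we pass from a standard module to a constituent. The same holds for general linear groups. So it does not increase from $\psi$ to the standard modules in the expansion of $\pi_\psi$, nor from these to $\phi_b$.

(b) By \eqref{theta}, we may assume that $\psi(w)$ is $0$ or $1$ and that the other multiplicities are large. Then $\Theta_\psi$ is balanced by (A1), which settles the case $\psi(w)=0$. Let $\psi(w)=1$. We must show that no term is tight.

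The element $C=w^*B^\vee-(BB^\vee-Z)/w$ lies in $R$, and
\[w\,w^*w^{*\vee}=C+C^\vee+(AA^\vee+BB^\vee-2Z)/w .\]
The last summand is a polynomial in the vertices. Since $w$ divides $\pi_\psi$, \eqref{Tmap} shows that $w^*\Theta_\psi$ is a sum of elements $\Theta_{\psi'}$ with $\psi'\ge0$. So it is balanced.

Write $\Theta_\psi=w^*X+X'$, where the terms of $X$ have $n_w=2$ and those of $X'$ have $n_w\ge2$. Then $w^*X'$ is balanced at $w$, and hence so is $(w^*)^2X$. Modulo $2$, \eqref{exch} gives $(w^*)^2=E/w$ plus a polynomial in the vertices, where $E=OZ_-+\cdots$ is a nonzero polynomial in the vertices other than $w$. So $EX/w$ is invariant under the flip, and therefore so is $y=X/w$. The tight part of $w^*X=(A+B)y$ is that of $A(y+y^w)$, which is zero.
\end{proof}

\begin{lemma}\label{coeff}
Let $Y$ be a set of inner squares at none of which $b$ splits. Then $c(\phi_b+\sum_{s\in Y}\partial s,\,b)=1$.
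\end{lemma}
\begin{proof}
Put $C_b=\sum_Hc(\phi_b+\partial H,b)\,x^H$, in variables $x_s$. If $b$ does not split at $s$, compare the coefficients of $sb$ in the second identity of \eqref{theta}. This gives $C_b=(1+x_s)C_{sb}$. Hence $C_b=C_f\prod(1+x_s)$, where the product is over the squares at which $b$ does not split, and $f$ splits everywhere.

Suppose a monomial $x^H$ of $C_f$ contributes to $\prod_{s\in Y}x_s$. Then $H_s\le0$ for every square which is not inner, so $H_s=0$ there by Lemma \ref{support}(a). Thus $\partial H$ involves only inner vertices. Since $n_w(f)=\phi_f(w)$, Lemma \ref{support}(b) gives $(\partial H)(w)\le0$ for all of them. But $\partial H$ has dimension zero. So $H=0$, and the coefficient is $c(\phi_f,f)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{arthur}]
Let $\pi$ be balanced, and take $b$ and $\psi$ from Lemma \ref{sweep}. By Lemma \ref{coeff} and (A1), $b$ is a term of some $\tilde\pi$ in the packet of $\psi$. It has the infinitesimal character of $\pi$, and it is unitary. By Proposition \ref{linked}, $S(\tilde\pi)$ is the linkage class of $b$, and this is contained in $S(\pi)$. So $b$ is a leading term of $\tilde\pi$, and $\tilde\pi=\pi$.
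\end{proof}

\section{Bad parity}\label{bad}
Now $M_h$ belongs to the bad class of $Sp$, so $h$ is odd. Fix an odd $N\ge h+2$, and let $\one_*$ stand for $\one$ or $\one_N$.

\subsection{The basis in the bad class}
\begin{lemma}\label{arcs}
If $\sigma=\rho\nu^x$ has coordinates in $\frac12+\Z$ of absolute value at most $h/2$, then $\sigma\rtimes\one_*$ is irreducible.
\end{lemma}
\begin{proof}
For characters, this is the known reducibility of the principal series of $SL(2,\R)$ and $SO(N+1,1)$. For $\sigma=\delta_m$ it follows from the $R$-group, since $\delta_m$ has bad parity for $Sp$ and occurs in the parameter of $\one_N$.

Let $\sigma=\delta_m\nu^x$ with $x>0$. It is a constituent of $\chi_1\nu^{c}\times\chi_2\nu^{d}$, where $c-d=m$ and $\chi_1\chi_2=\sgn^{m+1}$. Since $c+d\not\equiv m\pmod2$, the module $\chi_1\nu^c\times\chi_2\nu^{-d}$ is irreducible. So all three factors of $J(\chi_1\nu^c\times\chi_2\nu^d,\one_*)$ have a single level. The standard module $\sigma\rtimes\one_*$ then has a single level, and is irreducible.
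\end{proof}

By (A2), $\one$ has a single term. It does not split at the squares with $k=1$, by the lemma. Since $n_w(\one)$ is even, it splits at an even number of vertical squares at each inner vertex. By induction on $k$, it is a base point.

Thus $\cB_h$ consists of the elements $m\cdot\one$, where $m$ is a Laurent monomial in the vertices times a product of distinct squares. If $w$ has exponent $j$ in $m$, then $n_w(m\cdot\one)=2+2j$. In particular $\cB_{h-2}\subset\cB_h$, and linkage is generated by flips.

\subsection{Transfer to $SO(p,q)$}
Define $\Phi(\sigma\rtimes\one)=\sigma\rtimes\one_N$ on standard modules in $M_h$. This map is $R$-linear by (L2).

\begin{proposition}\label{transfer}
For every irreducible $\pi\in M_h$, one has $\Phi(\pi)=\pi^\natural$.
\end{proposition}
\begin{proof}
We compare the two Kazhdan--Lusztig bases. Irreducible representations correspond to simple equivariant perverse sheaves on the geometric parameter space of \cite{ABV}. A cocharacter $\gamma$ whose centralizer is dual to a Levi subgroup acts on this space, and the fixed locus is the parameter space of the Levi subgroup. By \cite{Br}, hyperbolic restriction takes simple perverse sheaves to sums of shifted ones, and Verdier duality exchanges $\gamma$ with $\gamma^{-1}$. Normalize the shift so that constant perverse sheaves are preserved; restriction is then transitive.

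Transposing the graded multiplicities gives an associative product $*$ on $R_q=R[q^{\pm1}]$, and an action on the Grothendieck group of each family with $q^{\pm1}$ adjoined. Let the bar fix irreducibles and invert $q$. For irreducible arguments,
\begin{equation}\label{bar}
\overline{\sigma*\sigma'}=\sigma'*\sigma,\qquad\overline{\sigma*\pi}=\sigma^\vee*\pi .
\end{equation}

Let $\sigma_1,\dots,\sigma_r$ be essentially square-integrable with decreasing exponents $\ge0$. At the corresponding point $(y,\lambda)$, the normal space to the orbit comes from roots that are negative on both $\lambda$ and $\mathrm{Ad}(y)\lambda$. These roots are negative on the Langlands exponent. So the weights of $\gamma$ on the normal space have one sign, and hyperbolic restriction computes the stalk. By \cite[Theorem 1.24]{ABV} and \cite{LV}, with the appropriate sign convention for $\gamma$,
\begin{equation}\label{std}
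\sigma_1*\dots*\sigma_r*\one_*=q^cI_\pi,\qquad I_\pi=\pi+\sum m_{\pi'}(q)\,\pi' .
\end{equation}
Here $\pi$ is the Langlands quotient, $m_{\pi'}\in q\Z[q]$, and $m_{\pi'}(1)$ is the multiplicity of $\pi'$ in the standard module. The same holds in $R_q$, for any decreasing exponents. With \eqref{bar}, this shows that reordering a product of $\sigma_i$'s in $R_q$ changes it by a power of $q$ and by products of smaller size.

By Lemma \ref{arcs}, $\sigma*\one_*=q^{c(\sigma)}\sigma^\vee*\one_*$ for $\sigma=\rho\nu^x$. We claim that $c(\sigma)$ can be made the same for $\one$ and $\one_N$. For $\sigma=\chi\nu^x$, it is zero for $\one$, where the parameter space is one orbit. For $\one_N$ it does not depend on $\chi$, by the symmetry $y\mapsto-y$. We may twist the action by a power of $q$ that is an odd additive function of the coordinates of the infinitesimal character. This preserves \eqref{bar} and \eqref{std}, and it lets us assume that $c(\chi\nu^x)=0$.

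Let $\sigma=\delta_m\nu^x$, with $\chi_1\nu^c\times\chi_2\nu^d=F+\sigma$ as in Lemma \ref{arcs}. Over $\mathbb Q(q)$, $\sigma$ is a combination of the two products of these characters. The relations for characters, and the fact that $\chi_1\nu^c$ and $\chi_2\nu^{-d}$ commute up to a power of $q$, give
\[\sigma*\one_*=(\alpha F^\vee+\beta\sigma^\vee)*\one_* ,\]
with the same $\alpha,\beta$ in both cases. Since $F^\vee*\one_*$ has a constituent of larger size than $\sigma\rtimes\one_*$, we get $\alpha=0$. This proves the claim.

Modulo the left ideal generated by the elements $\sigma-q^{c(\sigma)}\sigma^\vee$, the products in \eqref{std} span $R_q$ in our range. This follows by reordering, using induction on the size and on the number of negative exponents. Hence $\Phi_q(f*\one)=f*\one_N$ is well defined, and it commutes with the bar by \eqref{bar}. It sends $I_\pi$ to a power of $q$ times $I_{\pi^\natural}$. The power is trivial, since both are bar-invariant modulo terms of smaller size.

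Therefore $\Phi_q(\pi)$ is bar-invariant, and congruent to $\pi^\natural$ modulo the $q\Z[q]$-span of the irreducibles. So it equals $\pi^\natural$. Now put $q=1$.
\end{proof}

\begin{proposition}\label{badthm}
An irreducible $\pi\in M_{h-2}$ is balanced if and only if $\pi^\natural$ belongs to an Arthur packet. In that case all terms of $\pi$ have coefficient one and are connected by flips.
\end{proposition}
\begin{proof}
Write $\pi=\sum c_m\,m\cdot\one$. The monomials $m$ involve only inner vertices and squares. By Proposition \ref{transfer}, $\pi^\natural=\sum c_m\,m\cdot\one_N$. Expand this in the basis $\cB_{h'}$ of the good class of $SO$, with $h'\ge N$.

For a square $s$ of height less than $h$, the module $s\rtimes\one_N=\Phi(s\rtimes\one)$ is irreducible. So every term $b$ of $\one_N$ is non-split at $s$, and has the same $H_s$ as $\one_N$. For $\hgt(w)\le h-2$ it follows that $n_w(b)=2$. The products $mb$ are then distinct elements of $\cB_{h'}$, and $n_w$ and the flip act on them exactly as on $m\cdot\one$. So $\pi^\natural$ is balanced at such a $w$ if and only if $\pi$ is. At the remaining vertices $\pi^\natural$ is always balanced, since $\one_N$ is and $m$ does not involve them. The first assertion now follows from Theorem \ref{arthur}.

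In that case $\pi^\natural$ is unitary. Let $U$ be a high power of the product of the vertices of height at most $h$. By Proposition \ref{transfer}, $U\rtimes\pi^\natural$ and $U_w\rtimes\pi^\natural$ decompose exactly as $U\rtimes\pi$ and $U_w\rtimes\pi$ do. So Lemma \ref{local} applies as in Proposition \ref{linked}, and the terms of $\pi$ are connected by flips. Flips preserve coefficients, and the leading coefficient is one.
\end{proof}

Both half-integral factors of a unitary representation are tame, hence balanced. This gives:

\begin{corollary}\label{general}
If $\pi$ is an irreducible unitary representation of $Sp(2n,\R)$ with any real infinitesimal character, then $\pi_g$ and $\pi_b^\natural$ belong to Arthur packets.
\end{corollary}

\section{Proof of Theorem \ref{main}}\label{final}
\begin{lemma}\label{suff}
Let $\pi=\pi_g\times\pi_b$ with $\pi_g$ unitary. Suppose that $\pi_b\in M_h$ is balanced, and that its terms have coefficient one and are connected by flips. Assume also:
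\begin{itemize}
\item[(i)] if some term of $\pi_b$ splits at $v\nu^{1/2}$, then $v\rtimes\pi_g$ is irreducible;
\item[(ii)] if some term of $\pi_b$ is tight at $w$, then $w\nu^{1/2}\rtimes\pi_g$ is irreducible.
\end{itemize}
Then $\pi$ is unitary.
\end{lemma}
\begin{proof}
Let $U$ be a high power of the product of the vertices of the bad class. The module $U\rtimes\pi$ is Hermitian and multiplicity free. So it is the orthogonal sum of the irreducible modules $\pi_g\times Ub$, for $b\in S(\pi_b)$. The same applies to $U_w\rtimes\pi$.

Write $Ub=VY\cdot\one$, where $Y$ is the product of the squares at which $b$ splits. Starting from $V\rtimes\pi_g$, apply these squares one at a time. By (i), (L1) and Lemma \ref{comp}, each step gives unitary constituents. So the form is definite on each summand.

Suppose $b$ is tight at $w$. The pair $U_w(b+b^w)$ is a constituent of $VYw^*\rtimes\one$ for some $V$, where each square in $Y$ is one at which $b$ or $b^w$ splits. The module $w\rtimes\pi_g$ is irreducible by (A2) and (L1). By (ii) and Lemma \ref{comp}, the constituents of $w^*\rtimes\pi_g$ are unitary. Applying $V$ and $Y$ as before, we see that the summand $\pi_g\times U_w(b+b^w)$ of $U_w\rtimes\pi$ is unitary. Inducing from it, the form has the same sign on the summands for $b$ and $b^w$.

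All terms are connected by flips, so the form on $U\rtimes\pi$ is definite. Hence the form on $\pi$ is definite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (a), (b), and (c) for the finitely many $u$ in the statement. We may suppose $n_b>0$, and we take $h=2a+2$. Then $\pi_g$ is unitary, and Proposition \ref{badthm} applies to $\pi_b$. The monomials in $\pi_b$ involve only vertices and squares of height at most $2a$. By Corollary \ref{red} and (L1), condition (c) implies (i) and (ii). So $\pi$ is unitary by Lemma \ref{suff}.

Conversely, let $\pi$ be unitary. Conditions (a) and (b) hold by Corollary \ref{general}. Suppose that $u\rtimes\pi$ and $s\rtimes\pi$ are both reducible, where $s=u\nu^{1/2}$. Choose a large bound $h$ for the bad class, and $h+1$ for the good class. Then $u$ is an inner vertex for one class, and $s$ is an inner square for the other. By Corollary \ref{red}, the factor of $\pi$ in the first class has a term which is tight at $u$, and the other factor has a term which splits at $s$.

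Induce with a high power of all vertices of both classes except $u$. We obtain a unitary constituent $Y\times sb$. Here $Y$ is a $u$-irreducible pair, and $b$ is stable and does not split at $s$. Put $X=Y\times b$.

The representation $X$ satisfies the hypotheses of Lemma \ref{suff}. Its good factor is tame, hence unitary by Theorem \ref{arthur}. Its bad factor is a single term or a pair. Condition (i) holds because the good factor stays irreducible under every vertex other than $u$; when $u$ is good, the bad factor $b$ does not split at $s$. Condition (ii) can concern only $w=u$, and $s\rtimes b$ is irreducible. So $X$ is unitary.

The family $u\nu^y\rtimes X$ is irreducible for $0<y\le\frac12$, and it is unitary at $y=\frac12$. It is therefore unitary throughout. By Lemma \ref{comp}, $\mathcal R(u,X)$ is scalar. This contradicts Theorem \ref{one}(b), and proves (c).
\end{proof}

\end{document}
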